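\documentclass[11pt]{amsart}

\usepackage{amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newtheoremstyle{athm}{}{}{\itshape}{}{\scshape}{}{.5em}{\thmnote{#3}}
\theoremstyle{athm}
\newtheorem*{athm}{}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ppp}{\mathfrak{p}}
\newcommand{\qqq}{\mathfrak{q}}
\newcommand{\nnn}{\mathfrak{n}}
\newcommand{\se}{\subseteq}
\newcommand{\arr}{\rightarrow}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\FP}{{\rm FP}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\IA}{{\rm IA}}
\newcommand{\Mat}{{\rm M}}
\newcommand{\diag}{{\rm diag}}

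\begin{document}

\title[The $(n-1)$-st homology of $\SL_n$]{The $(n-1)$-st homology of $\SL_n$ over rings of higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $H_{n-1}(\SL_n(R),\z)$ has infinite rank for every $n\geq 2$ and every finitely generated commutative ring $R$ of Krull dimension at least three, and also for $R=\z[t]$. Over such a ring, $\SL_2$ is therefore never finitely generated and $\SL_3$ is never finitely presented. We also prove the conjecture of Mohammadi and Wortman that $G(\OO_K[t])$ is not of type $\FP_r$ when $G$ is a simple group of rank $r\geq 1$ over a number field $K$. Finally, we show that the automorphism group of the free metabelian group of rank four is not finitely presented.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

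For which finitely generated commutative rings $R$ is $\SL_n(R)$ finitely generated, or finitely presented? When are its homology groups finitely generated? These questions arise in algebraic $K$-theory, in geometric group theory and in the study of automorphisms of solvable groups. Recall that a group $\Gamma$ is of type $\FP_r$ if $\z$ has a free $\z\Gamma$-resolution which is finitely generated in degrees $\leq r$. Type $\FP_1$ is equivalent to finite generation, and finitely presented groups are of type $\FP_2$.

For rings of $S$-integers of number fields, all these properties hold. In higher Krull dimension, the known negative results concern rings of special shape. Grunewald, Mennicke and Vaserstein \cite{GMV} found free quotients of arbitrarily large rank of $\SL_2(\z[t])$. Krsti\'c and McCool \cite{KM} showed that $\SL_3(\z[t])$ is not finitely presented, and Cesa and Kelly \cite{CK} that its second rational cohomology is infinite dimensional (see also \cite{We}). Bux, Mohammadi and Wortman \cite{BMW} proved that $\SL_n(\z[t])$ is not of type $\FP_{n-1}$. Bachmuth and Mochizuki \cite{BM1} treated $\SL_2$ over most Laurent polynomial rings. Following Rapinchuk, Abramenko asked when $\SL_2$ of a finitely generated domain lies in a finitely generated subgroup of $\SL_2$ of its fraction field. He showed that it does not for the rings $R_0[s,t]$, where $R_0$ has infinitely many non-associate prime elements \cite{Ab}.

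Our first theorem needs no assumption on the shape of the ring once its dimension is at least three (see Theorem \ref{main}).

\begin{athm}[{\bf Theorem A.}]
Let $n\geq 2$. Then $H_{n-1}(\SL_n(R),\z)$ has infinite rank in each of the following cases.
\par {\rm (i)} $R$ is a finitely generated commutative algebra over $\z$ or over a field, and $\dim R\geq 3$.
\par {\rm (ii)} $R=\Lambda[t]$, where $\Lambda$ is a Dedekind domain with infinitely many prime ideals.
\end{athm}

Thus, for these rings, the abelianization of $\SL_2(R)$ and the Schur multiplier of $\SL_3(R)$ have infinite rank. For $R=\z[t]$, the theorem strengthens \cite{BMW} and extends \cite{CK} to all $n$.

Let $G$ be an absolutely almost simple group of $K$-rank $r\geq 1$ over a number field $K$. Mohammadi and Wortman conjectured that $G(\OO_K[t])$ is not of type $\FP_r$ \cite[Conjecture~1]{MW}, after treating the ranks one and two. Part (ii) of the next theorem proves this conjecture. Part (i), for $G=\SL_2$, answers the question of Rapinchuk and Abramenko for all domains of dimension at least three (see Theorems \ref{chev} and \ref{mw}).

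\begin{athm}[{\bf Theorem B.}]
{\rm (i)} Let $R$ be a finitely generated domain with $\dim R\geq 3$ and fraction field $F$. Let $G$ be a simply connected Chevalley group of rank $r\geq 1$. Then no group between $G(R)$ and $G(F)$ is of type $\FP_r$.
\par {\rm (ii)} Let $\Lambda$ be a domain with perfect fraction field $K$. Let $G\se \GL_N$ be a connected semisimple $K$-group of $K$-rank $r\geq 1$. Then no group between $G(\Lambda[t])$ and $G(K[t])$ is of type $\FP_r$.
\end{athm}

The method shares the step of inverting a prime with the computation of $H_2(\SL_2(\z[1/n]),\z)$ by Mirzaii, Ramos and Verissimo \cite{MRV}. They invert one prime $p$ at a time, and detect the new homology classes by the Mayer-Vietoris connecting map of Serre's amalgam \cite{Se}. This map takes values in the homology of an edge stabilizer. We invert a prime element $\tau$ of a domain $A$, and use the corresponding map
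\[
\delta: H_{n-1}(\SL_n(A[1/\tau]),\z)\arr \bigoplus_c H_0({\rm Stab}(c),\z),
\]
where $c$ runs over the orbits of chambers of the $\tau$-adic building. In \cite{MRV} the ring $A/\tau$ is a field and there is one orbit. When $A/\tau$ has dimension two there are infinitely many, and we construct commuting matrices whose homology classes reach infinitely many of them.

Two ideas are borrowed from other work. The use of apartments stabilized by groups of units to obstruct $\FP_r$ goes back to \cite{BW} and \cite{BMW}. The link between orbits of edges and non-principal ideals of $A/\tau$ is from \cite{BM1} and \cite{Ab}.

Let $\Phi_n$ be the free metabelian group of rank $n$, and let $\IA(\Phi_n)$ be the kernel of $\Aut(\Phi_n)\arr\GL_n(\z)$. Bachmuth and Mochizuki proved that $\Aut(\Phi_3)$ is not finitely generated \cite{BM2}, while $\Aut(\Phi_n)$ is finitely generated for $n\geq 4$ \cite{BM3}. One of the problems in \cite{BMS} asks whether the latter groups are finitely presented. The answer is negative in the first case (see Theorem \ref{meta}).

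\begin{athm}[{\bf Theorem C.}]
For $n\geq 3$, no group between $\IA(\Phi_n)$ and $\Aut(\Phi_n)$ is of type $\FP_{n-2}$. In particular, $\Aut(\Phi_4)$ is not finitely presented.
\end{athm}

The article is arranged as follows. Section~\ref{sec1} collects facts on prime elements and buildings. Section~\ref{sec2} defines the connecting map and evaluates it on abelian subgroups. Section~\ref{sec3} constructs homology classes of $\SL_n(A[1/\tau])$, and Section~\ref{sec4} deduces {\sf Theorem A}. Sections~\ref{sec5} and \ref{sec6} prove {\sf Theorems B} and {\sf C}. Section~\ref{sec7} discusses the sharpness of our bounds and ends with a conjecture.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Prime elements and buildings}\label{sec1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

All rings are commutative. If $\tau$ is a prime element of a domain $A$, then
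\begin{equation}\label{inter}
A[1/\tau]\cap A_{(\tau)}=A.
\end{equation}
If $A$ is noetherian, then $A_{(\tau)}$ is a discrete valuation ring.

\begin{lem}\label{blow}
Let $\tau$ be a prime element of a domain $A$, let $u\in A\setminus \tau A$ and $e\geq 1$. Then $A[u/\tau^e]/(\tau)$ is the polynomial ring over $A/(\tau,u)$ in the class of $u/\tau^e$.
\end{lem}
\begin{proof}
It suffices to show that $\tau^eT-u$ generates the kernel of $A[T]\arr A[u/\tau^e]$. If an element of the kernel has degree $l$ and leading coefficient $c$, then $\tau^e\mid cu^l$, and so $\tau^e\mid c$. We can therefore lower the degree by subtracting a multiple of $\tau^eT-u$.
\end{proof}

\begin{lem}\label{boundary}
Let $k_0$ be $\z$ or a field, and let $R$ be a domain, finitely generated over $k_0$, with $\dim R\geq 2$ and fraction field $F$. There is a discrete valuation ring $\OO$ of $F$, not containing $R$, with the following property. For every finite set $E\se F$, there are a finitely generated $k_0$-algebra $A\se F$ and a prime element $\tau$ of $A$ such that
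\[
\OO=A_{(\tau)},\qquad R\cup E\se A[1/\tau],\qquad \dim A/\tau=\dim R-1.
\]
\end{lem}
\begin{proof}
Replace $k_0$ by its image in $R$. Let $x_1,\dots,x_l\in R$ be a transcendence basis over $k_0$, and note that $l\geq 1$. The integral closure $A$ of $k_0[1/x_1,x_2,\dots,x_l]$ in $F$ is finitely generated over $k_0$. Let $\ppp$ be a prime of $A$ minimal over $1/x_1$. Then $\OO:=A_\ppp$ is a discrete valuation ring and $x_1\notin\OO$.

After inverting an element outside $\ppp$, we have $\ppp=\tau A$. Each element of $F$ has the form $\tau^ja/b$ with $a,b\in A$ and $b\notin\ppp$. So, after inverting one more such element, $R\cup E\se A[1/\tau]$. The last equality is the dimension formula for finitely generated domains over $k_0$.
\end{proof}

Let $F$ be a field with a discrete valuation $v$, valuation ring $\OO$, residue field $k$ and completion $\hat F$.

\begin{thm}[Bruhat-Tits]\label{BT}
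Let $G$ be a connected semisimple $\hat F$-group of $\hat F$-rank $r$. Assume that $G$ is split or that $k$ is perfect. Then $G(\hat F)$ acts on a Euclidean building $X$, which is a contractible polysimplicial complex of dimension $r$. Moreover:
\par {\rm (i)} Each maximal split torus $S$ has an apartment, an affine space under $X_*(S)\otimes\mathbb{R}$, on which $g\in S(\hat F)$ acts as the translation $\chi\mapsto -v(\chi(g))$.
\par {\rm (ii)} The stabilizers of chambers are open and bounded.
\par {\rm (iii)} If $G$ is a simply connected Chevalley group with Borel subgroup $B$, then the stabilizer in $G(F)$ of the standard chamber is the preimage of $B(k)$ in $G(\OO)$.
\end{thm}
\begin{proof}
See \cite{BrT}.
\end{proof}

For $\SL_n$, the vertices of $X$ are the homothety classes of $\OO$-lattices in $F^n$. The group $\GL_n(F)$ acts on $X$, and a matrix with unit determinant preserves the types of vertices. Every chamber has one vertex of each type, and $\SL_n(F)$ is transitive on chambers. The chambers containing $o:=[\OO^n]$ correspond to the complete flags in $k^n$.

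\begin{lem}\label{typeA}
Let $G$ be a connected semisimple $F$-group with maximal $F$-split torus $S$. There is an $F$-homomorphism $\iota:\prod_j\SL_{n_j}\arr G$ with finite kernel which maps the diagonal torus onto $S$.
\end{lem}
\begin{proof}
By \cite[Th\'eor\`eme 7.2]{BoT}, $G$ contains a split semisimple subgroup with maximal torus $S$. So we may assume that $G$ is split. We use the procedure of Borel and de Siebenthal. If an irreducible component of the root system is not of type $A$, then its highest root has a coefficient greater than one. Deleting the corresponding node of the extended Dynkin diagram gives a proper closed subsystem of the same rank. By repetition, we reach a closed subsystem of full rank whose components are all of type $A$. Take the simply connected cover of the corresponding subgroup.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
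\section{The Mayer-Vietoris connecting map}\label{sec2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let a group $\Gamma$ act on a Euclidean building $X$ of dimension $r\geq 1$, and let $C_\bullet(X)$ be the cellular chain complex. Let $P_\bullet$ be a free $\z\Gamma$-resolution of $\z$. Since $X$ is contractible, there is a $\Gamma$-chain map $P_\bullet\arr C_\bullet(X)$ over the identity of $\z$, unique up to homotopy. As $C_{r+1}(X)=0$, it induces a homomorphism
\[
\delta:H_r(\Gamma,\z)\arr H_r(C_\bullet(X)_\Gamma)\se C_r(X)_\Gamma.
\]
If $\Gamma$ preserves types, then $C_r(X)_\Gamma$ is free abelian on the orbits of chambers. For a tree, $\delta$ is the last connecting map of the Mayer-Vietoris sequence \cite[Chap.~VII, \S9]{Br}.

We call $H\se\Gamma$ a {\it period group} of an apartment $\Sigma$ if $H\simeq\z^r$ and $H$ acts on $\Sigma$ as a cocompact group of translations. We write $[H]\in H_r(\Gamma,\z)$ for the image of a generator of $H_r(H,\z)$.

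\begin{lem}\label{period}
Let $H$ be a period group of $\Sigma$.
\par {\rm (i)} We have $\delta([H])=\sum_c\pm c$, where $c$ runs over representatives of the $H$-orbits of chambers of $\Sigma$.
\par {\rm (ii)} Let $\phi:P_\bullet\arr C_\bullet(X)$ be any $H$-chain map over the identity of $\z$. Then every chamber of $\Sigma$ has nonzero coefficient in some element of $\phi(P_r)$.
\end{lem}
\begin{proof}
Both $C_\bullet(\Sigma)$ and $P_\bullet$ are free $\z H$-resolutions of $\z$. Choose an $H$-chain map $\psi:C_\bullet(\Sigma)\arr P_\bullet$ over the identity. Then $\phi\psi$ is $H$-homotopic to the inclusion $C_\bullet(\Sigma)\se C_\bullet(X)$.

Let $\omega=\sum_c\pm c\in C_r(\Sigma)$ lift the fundamental cycle of the torus $H\backslash\Sigma$. Since there are no cells of dimension $r+1$, we have $\phi\psi(\omega)=\omega$ in $C_r(X)_H$. Taking $\phi$ to be $\Gamma$-equivariant gives (i).

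For a chamber $c$ of $\Sigma$, the free orbit $Hc$ contributes a summand $\z$ to $C_r(X)_H$, in which $\omega$ has coefficient $\pm1$. Hence $\phi\psi(\omega)$ involves $hc$ for some $h\in H$, and $\phi(h^{-1}\psi(\omega))$ involves $c$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The \texorpdfstring{$(n-1)$-st homology of $\SL_n(A[1/\tau])$}{homology after inverting a prime}}\label{sec3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix $n\geq 2$. Let $\tau$ be a prime element of a noetherian domain $A$. Let $s\in A\setminus\tau A$ be such that
\[
V:=A/(\tau,s)
\]
is a discrete valuation ring. Let $\Lambda$ be a domain with a homomorphism $\Lambda\arr A$, and let $a_1,\dots,a_n,\pi\in\Lambda$. Put
\begin{equation}\label{fd}
f(z):=\prod_{i=1}^n(z-a_i),\qquad d:=f(0)f'(0)\prod_{i<j}(a_i-a_j).
\end{equation}
Throughout this section we assume:
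\par (a) $d$ is invertible in $\Lambda/\pi$;
\par (b) the image of $\pi$ in $V$ is neither zero nor a unit.

\noindent It follows that $d$ is a unit of $V$, and that $\tau$ divides neither $\pi$ nor $d$ in $A$. We extend $\Lambda\arr A$ to
\[
\Lambda[t]\arr A[1/\tau],\qquad t\mapsto s/\tau.
\]
Let $F$ be the fraction field of $A$, with its $\tau$-adic valuation $v$. The group $\Gamma:=\SL_n(A[1/\tau])$ acts on the building $X$ of $\SL_n(\hat F)$.

Choose $y_0\in\Lambda$ with $y_0f(0)\equiv 1\pmod\pi$, and put $y:=y_0+\pi t$. Then $v(y)=-1$. We identify column vectors of length $n$ with polynomials in $z$ of degree less than $n$, using the basis $1,z,\dots,z^{n-1}$. For such a polynomial $p$ over $\Lambda[t]$, write
\begin{equation}\label{div}
p\cdot\frac{f}{z-a_n}=qf+\rho,\qquad \deg_z\rho<n,
\end{equation}
and set $\theta(p):=q+y\rho$. This defines $\theta\in\Mat_n(\Lambda[t])$. Let
\[
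h_i:=1+(a_n-a_i)\theta,\qquad 1\leq i\leq n-1.
\]

For a permutation $\sigma\in S_n$, let $w_\sigma\in\GL_n(\Lambda)$ be the matrix with columns
\[
\prod_{l\leq j}(z-a_{\sigma(l)}),\qquad j=n-1,n-2,\dots,0.
\]
Over any field $k'$ in which the $a_i$ are distinct, the initial segments of these columns span a complete flag of ideals of $k'[z]/(f)$. Each such flag arises from exactly one $\sigma$. Let $c_\sigma$ be the chamber at $o$ given by the flag of $w_\sigma$ over $k$.

\begin{lem}\label{torus}
The matrices $h_i$ commute and lie in $\SL_n(\Lambda[t])$. Their images in $\Gamma$ generate a period group $H$ of an apartment $\Sigma$. The chambers $c_\sigma$, $\sigma\in S_n$, form a set of representatives of the $H$-orbits of chambers of $\Sigma$.
\end{lem}
\begin{proof}
Modulo $f-1/y$, the map $\theta$ is multiplication by $yf/(z-a_n)=1/(z-a_n)$. Thus $h_i$ is multiplication by $(z-a_i)/(z-a_n)$. The norm of $z-a_i$ is $(-1)^{n-1}/y$ for every $i$. This proves the first claim.

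By Hensel's lemma, $f-1/y$ has roots $z_1,\dots,z_n\in\hat\OO$ with $z_j\equiv a_j\pmod\tau$. Evaluation at these roots identifies $\hat\OO[z]/(f-1/y)$ with $\hat\OO^n$. Let $\Sigma$ be the apartment of this decomposition. It contains $o$, and its chambers at $o$ are the $c_\sigma$.

We have $v(z_j-a_i)=0$ for $i\neq j$. From $f(z_j)=1/y$ we get $v(z_j-a_j)=1$. So the eigenvalues of $h_i$ have valuation vector $e_i-e_n$. These vectors form a basis of the lattice of integer vectors with sum zero. Hence $H$ acts simply transitively on the vertices of $\Sigma$ of the same type as $o$. Each chamber has exactly one such vertex, which finishes the proof.
\end{proof}

The chambers $c_\sigma$ all lie in one $\Gamma$-orbit. We separate them by conjugating $H$. Fix an integer $M\geq 2$. By (a) and Hensel's lemma, there is $\eta\in\Lambda[t]$ such that $\zeta:=\pi\eta$ satisfies
\begin{equation}\label{hensel}
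yf(\zeta)\equiv 1\pmod{\pi^M}.
\end{equation}
Write $y_0f(0)=1+\pi b$. Expanding (\ref{hensel}) modulo $\pi^2$ gives
\begin{equation}\label{eta}
b+f(0)t+y_0f'(0)\eta\equiv 0\pmod\pi.
\end{equation}
For $1\leq m\leq M$, let $g_m\in\Mat_n(\Lambda[t])$ be the matrix with columns
\[
\pi^m,\quad z-\zeta,\quad z^2-\zeta^2,\quad\dots,\quad z^{n-1}-\zeta^{n-1}.
\]
Its determinant is $\pi^m$.

\begin{lem}\label{twist}
We have $g_m^{-1}h_ig_m\in\SL_n(\Lambda[t])$.
\end{lem}
\begin{proof}
The columns of $g_m$ form a basis of the $\Lambda[t]$-module of those $p$ with $p(\zeta)\equiv 0\pmod{\pi^m}$. By (\ref{div}) and (\ref{hensel}),
\[
\theta(p)(\zeta)\equiv y\big(q(\zeta)f(\zeta)+\rho(\zeta)\big)=y\,p(\zeta)\prod_{i<n}(\zeta-a_i)\pmod{\pi^m}.
\]
So this module is stable under $\theta$, and hence under $h_i$.
\end{proof}

\begin{lem}\label{coeff}
Let $Y\in A[1/\pi][z]$ have degree at most $e$, and let $\overline Y\in V[1/\pi][z]$ be its image. If $Y(\zeta)\in\pi^jA[1/\tau]$, then $\overline Y\in\pi^{j-e}V[z]$.
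\end{lem}
\begin{proof}
Let $C:=A[s/\tau]$. By Lemma \ref{blow}, $C/\tau$ is the polynomial ring $V[t]$. Thus $\tau$ is prime in $C$ and does not divide $\pi$. The element $\pi^{-j}Y(\zeta)$ lies in both $C[1/\pi]$ and $C[1/\tau]$, so it lies in $C$ by (\ref{inter}). Write $\overline Y=\sum_l b_lz^l$. Reducing modulo $\tau$, we obtain
\[
\sum_l b_l\pi^{l-j}\eta^l\in V[t].
\]
By (\ref{eta}), $\eta$ has degree one modulo the maximal ideal of $V$. So its powers are linearly independent over the residue field of $V$. It follows that $b_l\pi^{l-j}\in V$ for all $l$.
\end{proof}

\begin{prp}\label{distinct}
Let $m,m'\leq M$ be positive multiples of $2n$. If the chambers $g_m^{-1}c_\sigma$ and $g_{m'}^{-1}c_{\sigma'}$ lie in the same $\Gamma$-orbit, then $m=m'$ and $\sigma=\sigma'$.
\end{prp}
\begin{proof}
We may assume that $m\geq m'$. Let $\gamma\in\Gamma$ send $g_{m'}^{-1}c_{\sigma'}$ to $g_m^{-1}c_\sigma$, and put
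\[
U:=g_m\gamma g_{m'}^{-1}.
\]
Then $Uc_{\sigma'}=c_\sigma$, and $\det U=\pi^{m-m'}$ is a unit of $\OO$. Hence $U$ fixes $o$ and lies in $\GL_n(\OO)$. Its entries also lie in $A[1/\pi\tau]$, so they lie in $A[1/\pi]$ by (\ref{inter}). Let $\overline U$ be the image of $U$ over $V[1/\pi]$.

Let $U_j:=U(z^j)$ be the columns of $U$, and put $Y_j:=U_j-z^jU_0$. The polynomial $Y_j$ has degree at most $2n-2$. Evaluate the columns of $Ug_{m'}=g_m\gamma$ at $z=\zeta$. We find that $\pi^{m'}U_0(\zeta)$ and all $Y_j(\zeta)$ belong to $\pi^mA[1/\tau]$. By Lemma \ref{coeff},
\begin{equation}\label{bounds}
\overline U_0\in\pi^{m-m'-n+1}V[z],\qquad \overline U_j-z^j\overline U_0\in\pi^{m-2n+2}V[z].
\end{equation}
Since $m'\geq n-1$, all entries of $\overline U$ lie in $\pi^{m-m'-n+1}V$. Taking determinants gives
\[
m-m'\geq n(m-m'-n+1),
\]
that is, $m-m'\leq n$. Therefore $m=m'$ and $\det\overline U=1$.

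As $m\geq 2n$, we have $\overline U_j-z^j\overline U_0\in\pi V[z]$ by (\ref{bounds}). Take $j=n-1$ and compare the coefficients in degrees $\geq n$. This shows that $\overline U_0\in c+\pi V[z]$ for a constant $c\in V[1/\pi]$. Hence
\[
\overline U\in c\cdot 1+\pi\Mat_n(V),
\]
and $\det\overline U=1$ forces $c\in V^\times$.

Finally, $Uc_{\sigma'}=c_\sigma$ means that $w_\sigma^{-1}Uw_{\sigma'}$ is upper triangular modulo $\tau$. So $w_\sigma^{-1}\overline Uw_{\sigma'}$ is upper triangular. It follows that $w_\sigma^{-1}w_{\sigma'}$ is upper triangular over the residue field of $V$. The $a_i$ are distinct in that field, and so $\sigma=\sigma'$.
\end{proof}

\begin{thm}\label{local}
Under the assumptions of this section, the image of the composite
\[
H_{n-1}(\SL_n(\Lambda[t]),\z)\arr H_{n-1}(\SL_n(A[1/\tau]),\z)\overset{\delta}{\arr}C_{n-1}(X)_\Gamma
\]
has infinite rank.
\end{thm}
\begin{proof}
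Given $N\geq 1$, take $M=2nN$ and $m\in\{2n,4n,\dots,M\}$. By Lemmas \ref{torus} and \ref{twist}, $g_m^{-1}Hg_m$ is a period group of $g_m^{-1}\Sigma$, and its class comes from $\SL_n(\Lambda[t])$. By Lemma \ref{period}(i),
\[
\delta([g_m^{-1}Hg_m])=\sum_{\sigma\in S_n}\pm\, g_m^{-1}c_\sigma.
\]
By Proposition \ref{distinct}, these $N$ elements are nonzero and have disjoint supports in the free abelian group $C_{n-1}(X)_\Gamma$. Since $N$ is arbitrary, the theorem follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The \texorpdfstring{$(n-1)$-st homology of $\SL_n(R)$}{homology over finitely generated rings}}\label{sec4}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We can now prove {\sf Theorem A}.

\begin{thm}\label{main}
Let $n\geq 2$. Then $H_{n-1}(\SL_n(R),\z)$ has infinite rank in each of the following cases.
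\par {\rm (i)} $R$ is a finitely generated algebra over $\z$ or over a field, and $\dim R\geq 3$.
\par {\rm (ii)} $R=\Lambda[t]$, where $\Lambda$ is a Dedekind domain with infinitely many prime ideals.
\end{thm}
\begin{proof}
By Theorem \ref{local}, it suffices to find data as in Section \ref{sec3} such that $\Lambda[t]\arr A[1/\tau]$ factors through $R$.

(i) We take
\[
\Lambda=\z[x],\qquad a_i=x^i,\qquad \pi=1+xd,
\]
with $d$ as in (\ref{fd}). Condition (a) holds. The leading coefficient of $d$ is $\pm1$, so $\pi$ has positive degree over every field.

A homomorphism from $\z[x,t]$ to a quotient of $R$ lifts to $R$. Hence we may assume that $R$ is a domain of dimension three. By Lemma \ref{boundary}, we have $R\se A_0[1/\tau]$, where $A_0$ is finitely generated with the same fraction field as $R$, the quotient $A_0/\tau$ is a domain of dimension two, and some element of $R$ has negative $\tau$-adic valuation.

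Choose $0\neq b\in R$ with $A_0\se R[1/b]$. After multiplying $b$ by an element of $R$, we have $b=\beta\tau^{-e_0}$ with $e_0\geq 1$ and $\beta\in A_0\setminus\tau A_0$. The regular locus of $A_0/\tau$ is open and nonempty. So there is a maximal ideal $\nnn\ni\tau$ of $A_0$ such that $\beta\notin\nnn$ and $(A_0/\tau)_\nnn$ is regular. Then $A_1:=(A_0)_\nnn$ is a regular local ring of dimension three, with a regular system of parameters $\tau,u_1,u_2\in A_0$. Let $\kappa$ be its residue field.

Choose $l\geq 2$ with $u_1b^l,u_2b^l\in R$, and put $e:=le_0$. Define $\z[x,t]\arr R$ by
\[
x\mapsto u_1b^l=\frac{u_1\beta^l}{\tau^e},\qquad t\mapsto u_2b^l=\frac{u_2\beta^l}{\tau^e}.
\]
Let $s:=u_2\beta^l/\tau^{e-1}$, so that $t\mapsto s/\tau$. Let $A_2:=A_1[u_1b^l,s]$. Two applications of Lemma \ref{blow} show that $A_2/\tau$ is the polynomial ring $\kappa[x,s]$.

Choose an irreducible factor $\varpi$ of $\pi$ in $\kappa[x]$, and let $A$ be the localization of $A_2$ at the preimage of $(\varpi,s)$. Then $\tau$ is prime in $A$, it does not divide $s$, and $A/(\tau,s)=\kappa[x]_{(\varpi)}$. Thus (b) holds. Since $R\se A[1/\tau]$, we have the required factorization.

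(ii) The expression $d$ is a nonzero polynomial in $a_1,\dots,a_n$ in every characteristic. As $\Lambda$ is infinite, we can choose $a_i\in\Lambda$ with $d\neq0$. Take a maximal ideal $\ppp$ not containing $d$, and a nonzero $\pi\in\ppp$ with $\pi\equiv1\pmod d$. Then (a) and (b) hold for the polynomial ring $A=\Lambda_\ppp[s,\tau]$.
\end{proof}

\begin{rem}
For $n=2$, the map $\delta$ kills every element which fixes a vertex, and in particular every unipotent matrix. So, for the rings of Theorem \ref{main}, the quotient of $\SL_2(R)$ by the subgroup generated by all unipotent matrices has abelianization of infinite rank. In particular, $\SL_2(R)$ is not generated by elementary matrices for any of these rings.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finiteness properties of \texorpdfstring{$G(R)$}{G(R)}}\label{sec5}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

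Let $R$ be a domain with fraction field $F$, and let $v$ be a discrete valuation of $F$ which is negative on some element of $R$. Let $G\se\GL_N$ be a connected semisimple $F$-group which has the same rank $r\geq1$ over $F$ and over $\hat F$. Assume that $G$ is split or that $k$ is perfect. Let $X$ be the building of $G(\hat F)$, and let $c_0$ be a chamber in the apartment of a maximal $F$-split torus.

We write $G(R):=G(F)\cap\GL_N(R)$. For an ideal $I$, we denote by $G(R,I)$ the subgroup of matrices congruent to $1$ modulo $I$. The units in the next proof are modelled on those of \cite{BMW}. The additional point is that their apartments can be made to pass through a prescribed chamber.

\begin{prp}\label{dense}
Let $I\neq0$ and $g\in G(F)$. Then $gc_0$ lies in an apartment which has a period group in $G(R,I)$.
\end{prp}
\begin{proof}
We begin with a construction in $\SL_n$. Choose distinct $a_1,\dots,a_n\in F$, and let $D:=\diag(a_1,\dots,a_n)$. Let $\Pi$ be the permutation matrix of an $n$-cycle. The matrices
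\[
u_i(y):=\Pi+y(D-a_i),\qquad 1\leq i\leq n,
\]
commute. Each has determinant $(-1)^{n-1}$, because $D-a_i$ has a zero on its diagonal. Thus, for $i<n$,
\[
h_i(y):=u_i(y)u_n(y)^{-1}\in\SL_n(F[y]),\qquad h_i(0)=1.
\]

Now let $y\in F$ and $v(y)\arr-\infty$. The matrix $D+y^{-1}\Pi$ tends to $D$, which has distinct eigenvalues. By Hensel's lemma, its eigenvalues eventually lie in $\hat F$, and these and the spectral projections tend to those of $D$. Hence
\[
D+y^{-1}\Pi=p\,\diag(z_1,\dots,z_n)\,p^{-1},\qquad p\in\SL_n(\hat F),\quad p\arr1,\quad z_j\arr a_j.
\]
The eigenvalue $y(z_j-a_i)$ of $u_i(y)$ has valuation $v(y)+O(1)$ for $j\neq i$. By the determinant, the remaining one has valuation $-(n-1)v(y)+O(1)$. So the diagonal matrix $p^{-1}h_i(y)p$ has valuation vector
\[
-nv(y)(e_i-e_n)+O(1).
\]
These $n-1$ vectors are linearly independent when $v(y)$ is sufficiently negative.

The chamber $gc_0$ lies in the apartment $\Sigma_0$ of a maximal $F$-split torus $S$. Take $\iota:\prod_j\SL_{n_j}\arr G$ as in Lemma \ref{typeA}, and apply the above construction in each factor. We obtain commuting elements $\gamma_1(y),\dots,\gamma_r(y)\in G(F[y])$ with $\gamma_i(0)=1$. We also obtain elements $p_y\in G(\hat F)$ which tend to $1$ as $v(y)\arr-\infty$. By Theorem \ref{BT}, if $v(y)$ is sufficiently negative, then the $\gamma_i(y)$ generate a period group of $p_y\Sigma_0$, and $p_y$ fixes $gc_0$.

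Clearing denominators, we find $0\neq b\in R$ such that all $\gamma_i(y)^{\pm1}$ lie in $1+\Mat_N(I)$ whenever $y\in bR$. The ideal $bR$ contains elements of arbitrarily negative valuation. This completes the proof.
\end{proof}

\begin{prp}\label{cocompact}
Let $G(R)\se\Gamma\se G(F)$, and let $J$ be the stabilizer of $c_0$ in $G(F)$. If $\Gamma$ is of type $\FP_r$, then $\Gamma\backslash G(F)/J$ is finite.
\end{prp}
\begin{proof}
Take a free resolution $P_\bullet$ with $P_r$ finitely generated, and a $\Gamma$-chain map $\phi:P_\bullet\arr C_\bullet(X)$ over the identity. Only finitely many $\Gamma$-orbits of chambers occur in $\phi(P_r)$. By Proposition \ref{dense} and Lemma \ref{period}(ii), every chamber $gc_0$, $g\in G(F)$, occurs.
\end{proof}

The next two theorems make up {\sf Theorem B}.

\begin{thm}\label{chev}
Let $R$ be a finitely generated domain with $\dim R\geq3$ and fraction field $F$. Let $G$ be a simply connected Chevalley group of rank $r\geq1$. If $G(R)\se\Gamma\se G(F)$, then $\Gamma$ is not of type $\FP_r$.
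\end{thm}
\begin{proof}
Suppose that it is. We use the valuation ring $\OO$ of Lemma \ref{boundary} and the standard chamber $c_0$. The group $\Gamma$ is finitely generated, and $\Gamma\backslash G(F)/J$ is finite by Proposition \ref{cocompact}. In Lemma \ref{boundary}, let $E$ contain the entries of generators of $\Gamma$, of double coset representatives, and of their inverses. Then
\[
G(F)=G(A[1/\tau])\,J.
\]
Since $J\se G(\OO)$, it follows from (\ref{inter}) that $G(\OO)=G(A)J$.

Put $\overline A:=A/\tau$, a domain with fraction field $k$. Let $\alpha$ be a simple root, $P_\alpha\supseteq B$ the corresponding minimal parabolic subgroup, and $w\in k$. The root element $x_{-\alpha}(w)$ lifts to $G(\OO)$. By Theorem \ref{BT}(iii), it therefore lies in $G(\overline A)B(k)$. So the $k$-point $x_{-\alpha}(w)B$ of $G/B$ extends to an $\overline A$-point. The extension lies in the closed subscheme $P_\alpha/B\simeq\mathbb{P}^1$.

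Hence, for every prime $\qqq$ of $\overline A$ and every $w\in k^\times$, one of $w$ and $w^{-1}$ lies in $\overline A_\qqq$. Thus all local rings of $\overline A$ are noetherian valuation rings, and $\dim\overline A\leq1$. But $\dim\overline A=\dim R-1\geq2$.
\end{proof}

\begin{thm}\label{mw}
Let $\Lambda$ be a domain with perfect fraction field $K$. Let $G\se\GL_N$ be a connected semisimple $K$-group of $K$-rank $r\geq1$. If $G(\Lambda[t])\se\Gamma\se G(K[t])$, then $\Gamma$ is not of type $\FP_r$.
\end{thm}
\begin{proof}
Take $R=\Lambda[t]$, $F=K(t)$ and $v=-\deg$, so that $\hat F=K((1/t))$. We first check that the $\hat F$-rank of $G$ is $r$. Let $S$ be a maximal $K$-split torus, so that $Z_G(S)/S$ is anisotropic over $K$. Its scheme of proper parabolic subgroups is projective and has no $K$-point, and so it has no $\hat F$-point. Its central torus remains anisotropic, since $K$ is algebraically closed in $\hat F$. This proves the claim.

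Suppose that $\Gamma$ is of type $\FP_r$. The group $J$ is bounded, so $L_0:=\sum_{g\in J}g\OO^N$ is a $J$-stable lattice in $F^N$. By Proposition \ref{cocompact}, $\Gamma$ has finitely many orbits on the set of lattices $G(F)L_0$. The function
\[
h^0(L):=\dim_K(K[t]^N\cap L)
\]
is finite and $\Gamma$-invariant, and hence is bounded on this set.

Choose a cocharacter $\mu$ of $S$ having a positive weight on some nonzero $e\in K^N$. For $j\geq0$, the lattice $\mu(t^j)L_0$ contains $e,te,\dots,t^je$. Thus $h^0(\mu(t^j)L_0)>j$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The automorphism group of a free metabelian group}\label{sec6}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $n\geq3$ and $R:=\z[\Phi_n^{\rm ab}]=\z[x_1^{\pm1},\dots,x_n^{\pm1}]$, with fraction field $F$. Let $\epsilon$ be the row $(x_1-1,\dots,x_n-1)$, and let $N:=\{\xi\in R^n:\epsilon\xi=0\}$.

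\begin{thm}[Magnus, Bachmuth]\label{magnus}
The commutator subgroup of $\Phi_n$ is isomorphic to $N$ as an $R$-module. The group $\IA(\Phi_n)$ is isomorphic to $\{g\in\GL_n(R):\epsilon g=\epsilon\}$, compatibly with the actions on $N$.
\end{thm}
\begin{proof}
See \cite{Ba}.
\end{proof}

We identify $W:=N\otimes_RF$ with $F^{n-1}$ by means of the first $n-1$ coordinates. Write $\epsilon=(\epsilon',x_n-1)$. As in \cite{BE}, the map
\begin{equation}\label{embed}
\SL_{n-1}(R,(x_n-1))\arr\IA(\Phi_n),\qquad
h\mapsto\begin{pmatrix}h&0\\ \epsilon'(1-h)/(x_n-1)&1\end{pmatrix}
\end{equation}
is an injective homomorphism. The image of $h$ acts on $W$ as $h$.

The whole group $\Aut(\Phi_n)$ acts on $N$ and on $W$ only semilinearly, with respect to the action of $\GL_n(\z)$ on monomials. So we have to use many valuations at once. For each surjection $\lambda:\z^n\arr\z$, define a discrete valuation of $F$ by
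\[
v_\lambda\Big(\sum_\alpha c_\alpha x^\alpha\Big):=\min\{\lambda(\alpha):c_\alpha\neq0\}.
\]
Let $\OO_\lambda$ be its valuation ring, and let $X_\lambda$ be the building of $\OO_\lambda$-lattices in $W$. It has dimension $n-2$. The group $\Aut(\Phi_n)$ acts on the disjoint union of the $X_\lambda$.

A basis $\mathbf e=(e_i)$ of $W$ {\it splits} a norm $\nu$ if $\nu(\sum c_ie_i)=\max|c_i|\nu(e_i)$. The classes, up to scaling, of the norms split by $\mathbf e$ form an apartment $\Sigma_\lambda(\mathbf e)$ of $X_\lambda$. Every simplex lies in such an apartment (see \cite{Pa}). For a set $\FF$ of bases, let $\Sigma_\lambda(\FF)$ be the union of their apartments.

\begin{lem}\label{gauss}
Let $\mathbf e$ and $\mathbf f$ be bases of a finite dimensional $F$-vector space. There is a finite set of bases, independent of the valuation, with the following property. If $\mathbf e$ splits a norm $\nu$ and $\mathbf f$ splits a norm $\nu'$, then some basis in the set splits both.
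\end{lem}
\begin{proof}
This is Gaussian elimination. Write $f_j=\sum_ig_{ij}e_i$, and choose $(i,j)$ for which $|g_{ij}|\nu(e_i)/\nu'(f_j)$ is maximal. Then
\[
\{f_j\}\cup\{e_l:l\neq i\}\quad\text{and}\quad\{f_j\}\cup\{f_l-g_{il}g_{ij}^{-1}f_j:l\neq j\}
\]
split $\nu$ and $\nu'$, respectively. Removing $f_j$ leaves two bases of the same hyperplane, which depend only on $(i,j)$. There are finitely many pairs $(i,j)$, and we conclude by induction on the dimension.
\end{proof}

Let $\lambda_0$ be the last coordinate of $\z^n$.

\begin{prp}\label{frames}
Let $\IA(\Phi_n)\se\Gamma\se\Aut(\Phi_n)$, and assume that $\Gamma$ is of type $\FP_{n-2}$. Then there is a finite set $\FF$ of bases of $W$ such that every vertex of $X_{\lambda_0}$ has a $\Gamma$-translate in $\Sigma_\lambda(\FF)$ for some $\lambda$.
\end{prp}
\begin{proof}
Let $D_\bullet\se\prod_\lambda C_\bullet(X_\lambda)$ consist of the families $(\xi_\lambda)$ for which there is one finite set $\FF$ such that each $\xi_\lambda$ is supported in $\Sigma_\lambda(\FF)$. This is a complex of $\Gamma$-modules, with a surjective augmentation to $\prod_\lambda\z$.

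We claim that it is a resolution. Fix a basis $\mathbf e$ and points $o_\lambda\in\Sigma_\lambda(\mathbf e)$. Given $\FF$, Lemma \ref{gauss} provides a finite set $\FF'$ such that $\Sigma_\lambda(\FF')$ contains all geodesics from $o_\lambda$ to $\Sigma_\lambda(\FF)$, for every $\lambda$. Thus each $\Sigma_\lambda(\FF)$ contracts to a point inside $\Sigma_\lambda(\FF')$, which proves the claim.

Take a free resolution $P_\bullet$ with $P_{n-2}$ finitely generated. The diagonal map $\z\arr\prod_\lambda\z$ lifts to a $\Gamma$-chain map $\phi:P_\bullet\arr D_\bullet$. Choose a finite set $\FF$ which works for the images of the generators of $P_{n-2}$. Then every chamber occurring in $\phi(P_{n-2})$ has a translate in some $\Sigma_\lambda(\FF)$.

The $\lambda_0$-component of $\phi$ is an $\IA(\Phi_n)$-chain map over the identity of $\z$. We have $v_{\lambda_0}(x_n^{-1})<0$. So, by (\ref{embed}) and Proposition \ref{dense}, each chamber of $X_{\lambda_0}$ lies in an apartment with a period group in $\IA(\Phi_n)$. By Lemma \ref{period}(ii), it occurs in $\phi(P_{n-2})$.
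\end{proof}

We come to {\sf Theorem C}.

\begin{thm}\label{meta}
If $n\geq3$ and $\IA(\Phi_n)\se\Gamma\se\Aut(\Phi_n)$, then $\Gamma$ is not of type $\FP_{n-2}$.
\end{thm}
\begin{proof}
For each $\lambda$, let $Q_\lambda:=\z[\ker\lambda]\se R$, and let $\tau$ be a monomial with $v_\lambda(\tau)=1$. Then $R\cap\OO_\lambda=Q_\lambda[\tau]$. For a prime $\qqq$ of $Q_\lambda$, let $A_\qqq$ be the localization of $Q_\lambda[\tau]$ at $(\qqq,\tau)$. We say that an $\OO_\lambda$-lattice $L\se W$ is {\it singular at} $\qqq$ if the $A_\qqq$-module
\[
L_\qqq:=L\cap A_\qqq[1/\tau]N
\]
is not free. This depends only on the homothety class of $L$. It is preserved by the action of $\Aut(\Phi_n)$ on triples $(\lambda,L,\qqq)$.

Suppose that $\Gamma$ is of type $\FP_{n-2}$, and take $\FF$ as in Proposition \ref{frames}. Choose $0\neq\Delta\in R$ such that each member of $\FF$ is an $R[1/\Delta]$-basis of $N[1/\Delta]$. Let $\Delta_\lambda\in Q_\lambda$ be the coefficient of the lowest power of $\tau$ in $\Delta$. If $\Delta_\lambda\notin\qqq$, then $\Delta$ is a unit of $A_\qqq[1/\tau]$. In that case, for $\mathbf e\in\FF$ and $L=\bigoplus_i\tau^{m_i}\OO_\lambda e_i$, we have $L_\qqq=\bigoplus_i\tau^{m_i}A_\qqq e_i$ by (\ref{inter}). Therefore,
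\begin{equation}\label{sing}
\text{if a vertex of $\Sigma_\lambda(\FF)$ is singular at $\qqq$, then $\Delta_\lambda\in\qqq$.}
\end{equation}

Let $p$ be a prime number dividing no nonzero coefficient of $\Delta$. Let $\varphi\in\z[T]$ be monic and irreducible modulo $p$. We choose its degree greater than one, and greater than the diameter of the support of $\Delta$ in $\z^n$. For $\lambda_0$, take $\tau=x_n$ and
\[
\qqq:=(p,\varphi(x_1)),\qquad
L:=\{\xi\in\OO_{\lambda_0}^{n-1}:p\xi_1+\varphi(x_1)\xi_2\in\tau\OO_{\lambda_0}\}.
\]
The ring $A_\qqq$ is regular local of dimension three, with parameters $p,\varphi(x_1),\tau$. Since $x_n-1$ is a unit in it, $A_\qqq[1/\tau]N=A_\qqq[1/\tau]^{n-1}$. We get an exact sequence
\[
0\arr L_\qqq\arr A_\qqq^{n-1}\arr\mathfrak m\arr0,
\]
where $\mathfrak m$ is the maximal ideal of $A_\qqq/\tau$. The module $\mathfrak m$ has depth one, and so it has projective dimension two over $A_\qqq$. Hence $L$ is singular at $\qqq$.

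Some translate of $[L]$ lies in some $\Sigma_\lambda(\FF)$. It is singular at a prime $(p,\varphi(x^\alpha))$ with $0\neq\alpha\in\ker\lambda$. By (\ref{sing}), $\varphi(x^\alpha)$ divides $\Delta_\lambda$ modulo $p$. As $\Delta_\lambda$ is nonzero modulo $p$, its Newton polytope contains a translate of the segment from $0$ to $(\deg\varphi)\alpha$. This contradicts the choice of $\deg\varphi$.
\end{proof}

\begin{rem}
Let $F_4$ be the free group of rank four. The group $\Aut(F_4)$ is finitely presented, and it maps onto $\Aut(\Phi_4)$ \cite{BM3}. By Theorem \ref{meta}, the kernel of this map is not the normal closure of a finite set.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On the finiteness length of \texorpdfstring{$\SL_n(R)$}{SLn(R)}}\label{sec7}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The {\it finiteness length} of a group is the supremum of the $m$ for which it is of type $\FP_m$. Our theorems bound this number from above. In the following cases the bound is attained.

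\begin{prp}\label{sharp}
Let $R$ be a polynomial or Laurent polynomial ring in finitely many variables over $\z$ or over a finite field, with $\dim R\geq3$. Then $\SL_3(R)$ has finiteness length one. So does $\Aut(\Phi_4)$.
\end{prp}
\begin{proof}
By Suslin \cite{Su}, $\SL_3(R)$ is generated by elementary matrices. The commutator relations then show that it is finitely generated. The group $\Aut(\Phi_4)$ is finitely generated by \cite{BM3}. Now apply Theorems \ref{main} and \ref{meta}.
\end{proof}

We have proved no lower bounds in higher rank. In particular, Theorem \ref{meta} says nothing about finite presentability of $\Aut(\Phi_n)$ for $n\geq5$. Nor does Theorem \ref{main} cover all rings of dimension two; for example, it does not apply to $\z[t,t^{-1}]$. For the rings of Proposition \ref{sharp}, we expect that degree $n-1$ is the first in which finiteness fails.

\begin{conj}
Let $R$ be as in Proposition \ref{sharp}. Then $\SL_n(R)$ has finiteness length $n-2$ for every $n\geq2$.
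\end{conj}

\end{document}
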